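\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\newtheorem{Cor}[Main]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rk}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\Tv}{T^{\mathrm{v}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\CZ}{CZ}

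\begin{document}

\title[Salamon's conjecture without monotonicity]{Salamon's conjecture without monotonicity: the Calabi--Yau symmetric product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Salamon conjectured that the monopole Floer homology of a three-manifold fibred over the circle, with fibre $\Sigma$ of genus $g$, is the symplectic Floer homology of the associated bundle of vortex moduli spaces $\sym^r(\Sigma)$. We prove this, over the mod 2 Novikov field, in the Calabi--Yau degree $r=g-1$. This degree contains all the torsion $\spinc$-structures and admits no monotone perturbation.

The argument also applies, for arbitrary vortex classes, when $r\geq g$ or $r<g/2$. The conjecture therefore holds throughout the range in which Perutz formulated it.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Two Floer theories for a fibred three-manifold}
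Let $\pi\colon Y\to S^1=\R/\Z$ be a closed oriented three-manifold fibred over the circle, with connected fibre $\Sigma$ of genus $g\geq 2$ and vertical tangent bundle $E$. Fix $\Gamma\in H_1(Y;\Z)$ with $r=\Gamma\cdot[\Sigma]\geq 1$. Two Floer groups are attached to these data. Both are vector spaces over the Novikov field $\Lambda$ of series $\sum a_iT^{\lambda_i}$, where $a_i\in\Z/2$ and $\lambda_i\to+\infty$.

\subsubsection{Symplectic Floer homology}
A complex structure $j$ on $E$ makes the relative symmetric product $Z=\sym^r_{S^1}(Y;j)$ a smooth bundle of complex manifolds. Let $\Omega$ be a closed two-form on $Y$, positive on the fibres, and let $\tau$ be a constant such that $w=[\tau\Omega]$ satisfies $w(\Sigma)>2\pi r$. The vortex equations then give $Z$ a closed, fibrewise-K\"ahler two-form \cite{Sal,Per}. By \cite[Theorem 1]{Per} its class is
\[ W=2\pi\big(w^{[1]}-\pi\,1^{[2]}\big)\in H^2(Z;\R). \]
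Here $a^{[k]}$ is the push-forward to $Z$ of the product of $a$ with the $k$th power of the class of the universal divisor in $Z\times_{S^1}Y$.

When $r\geq g-1$ or $r<g/2$ the fibres of $Z$ are weakly monotone, and this locally Hamiltonian fibration has a Floer homology, which does not depend on $j$ \cite[\S1.3]{Per}. A section of $Z$ traces out a one-cycle in $Y$. We write $HF_*(Z;W)_\Gamma$ for the summand generated by the sections of class $\Gamma$.

\subsubsection{Monopole Floer cohomology}
The class $\Gamma$ determines a $\spinc$-structure $\fs_\Gamma$, with $c_1(\fs_\Gamma)=c_1(E)+2\PD(\Gamma)$.

\begin{Defn}
For non-zero $c\in H^2(Y;\R)$, the {\bf perturbed monopole Floer cohomology} $HM^*(Y,\fs;c)$ is the group of \cite[Chapter VIII]{KM} defined by a closed perturbing two-form of class $2\pi c_1(\fs)+\kappa c$, $\kappa\gg0$, normalised as in \cite{LT}. Its coefficients are the local system with fibre $\Lambda$ and holonomy $T^{c(A)}$ around the loop of configurations corresponding to $A\in H_2(Y;\Z)$.
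\end{Defn}

For this perturbation the periods of the Chern--Simons--Dirac functional are proportional to $c$. The value of $\kappa$ is immaterial \cite[\S31]{KM}.

\subsection{Statement of results}
Salamon conjectured that the two theories agree \cite[Conjecture 10.1]{Sal}. Perutz \cite[\S1.3]{Per} and Usher \cite{U2} restated the conjecture for Kronheimer and Mrowka's groups.

\begin{Main}\label{main}
Suppose that
\begin{enumerate}
\item[(a)] $r=g-1$; or
\item[(b)] $r\geq g$ or $r<g/2$.
\end{enumerate}
Then, for every $\Gamma$ of degree $r$ and every $w$ with $w(\Sigma)>2\pi r$, there is an isomorphism of relatively graded $\Lambda$-vector spaces
\[ HF_*(Z;W)_\Gamma\;\cong\; HM^{-*}(Y,\fs_\Gamma;c),\qquad c=2\pi\big(w-2\pi\PD(\Gamma)\big). \]
\end{Main}

\begin{Rk}
The class $c$ is the one whose periods match those of $W$; see (\ref{periods}). This is the normalisation of \cite{U2}. The perturbation class in \cite{Per} is written, tentatively, with other numerical constants.
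\end{Rk}

Case (a) is our main concern. There $c_1(\fs_\Gamma)$ vanishes on the fibre while $c$ is positive on it, so no choice of $w$ makes the theory monotone. The matrix entries of the differentials are power series, and neither spheres in $Z$ nor fibres in $\R\times Y$ can be prevented from bubbling by an index count. Every torsion $\spinc$-structure falls under (a), whichever fibration of $Y$ is used. This has a purely symplectic consequence.

\begin{Cor}
Let $\fs$ be a torsion $\spinc$-structure on $Y$ and let $c\in H^2(Y;\R)$. For each fibration of $Y$ with fibre $\Sigma$ of genus $g\geq2$ and $c(\Sigma)>0$, define $\Gamma$ by $\fs=\fs_\Gamma$ and put $w=c/2\pi+2\pi\PD(\Gamma)$. Then $HF_*(\sym^{g-1}_{S^1}(Y);W)_\Gamma$ is independent of the fibration.
\end{Cor}
\begin{proof}
We have $0=\langle c_1(\fs),[\Sigma]\rangle=2(r+1-g)$, so Theorem \ref{main}(a) identifies each of these groups with $HM^{-*}(Y,\fs;c)$.
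\end{proof}

When $b_1(Y)\geq2$, the corollary equates Floer homologies of symplectomorphisms of manifolds of arbitrarily large dimension.

The theorem has limits. We work in characteristic two, and we do not show that the isomorphism is canonical, or that it respects module structures or cobordism maps. We say nothing about the range $g/2\leq r<g-1$, which is excluded in \cite{Per}.

\subsection{Periodic Floer homology and earlier work}
Salamon's evidence was an adiabatic limit. We go instead through Hutchings' periodic Floer homology \cite{H1}, which counts holomorphic curves in $\R\times Y$ and which Lee and Taubes identified with monopole Floer cohomology \cite{LT}. As they point out, periodic Floer homology is fixed-point Floer homology when $r=1$, and for larger $r$ its curves ought to correspond to sections of $\R\times Z$.

That `tautological correspondence' comes from Donaldson and Smith \cite{DS,Smi}; see also \cite{ST}. Usher used it to equate the Donaldson--Smith and Gromov invariants of closed Lefschetz fibrations of high degree \cite{U1}. On the Floer-theoretic side, he showed that the vortex monodromy converges uniformly to the symmetric product of the surface monodromy as $\tau\to\infty$, and that $HF$ is independent of $\tau$ \cite{U2}. He also noticed that a doubled hyperbolic fixed point can be perturbed away. The comparison of the two homologies was left open there.

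We compare both theories with an intermediate complex $(V,\partial_\infty)$, introduced in Section \ref{curves}. It counts curves without fibre components, for an almost complex structure which makes the fibration holomorphic. There are two obstacles.

First, the corresponding sections solve Floer's equation for a vector field which is only H\"older continuous. In Section \ref{floer} we smooth that field without keeping it Hamiltonian, and prove that the energy bounds survive.

Second, periodic Floer homology is defined by perturbing the almost complex structure so as to destroy the holomorphic fibres \cite[Theorem 1.8(b)]{H1}, and fibres may bubble off as the perturbation is removed. In Section \ref{pfh} we show that, when $r=g-1$, this can happen only where a section meets a certain canonical divisor of $\sym^{g-1}(\Sigma)$ determined by the perturbation. (Compare Lee and Parker's localisation of Gromov--Witten invariants to a canonical divisor \cite{LP}.) We choose the perturbation so that the algebraic intersection numbers vanish, and then cancel all the bubbled curves by a cobordism. No gluing theorem for multiple fibres is needed.

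Three further devices are borrowed. The elimination of elliptic orbits is due to Colin, Ghiggini and Honda \cite{CGH}. The use of a restriction on the orbits to control multiple covers in a cobordism follows Hutchings \cite{H4} and Chen \cite{Che}. The comparison of nearby cohomology classes in Lemma \ref{continuation} adapts an idea of L\^e and Ono \cite{LO}.

Throughout, $K$ denotes a positive constant which may change from line to line.

\section{Curves and sections}\label{curves}
\subsection{Review of periodic Floer homology}
\subsubsection{Orbits}
Since $c(\Sigma)>0$, we can represent $c$ by a closed form $\omega$ which is positive on the fibres. Let $R$ be the lift of $\partial_t$ to $\ker\omega$. Call a closed orbit of $R$ {\bf short} if its period is at most $r$.

By adding an exact form to $\omega$, we arrange that all closed orbits are non-degenerate and that \emph{all short orbits are hyperbolic}; cf.\ \cite[Theorem 2.5.2]{CGH}, \cite[\S4.3.3]{Che}. This is done by induction on the period $p$. Near an elliptic orbit, one makes the return map a rotation, and then lets the angle vary with the radius so that it reaches $\pi$ at the centre without crossing $2\pi\Z$. A small perturbation makes the centre hyperbolic, and the new orbits have period at least $2p$.

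After a further small perturbation, each short orbit $\gamma$ has a tubular neighbourhood, its {\bf tube}, with a complex fibre coordinate $z$, defined up to sign, in which the flow is
\begin{equation}\label{model} \dot z=\lambda_\gamma\bar z,\qquad \lambda_\gamma>0. \end{equation}
We use only complex structures $j$ for which these coordinates are holomorphic.

An {\bf orbit set} is a sum $x=\sum m_i\gamma_i$ of distinct embedded closed orbits, with $m_i\geq1$ and total class $\Gamma$. It is {\bf simple} if all $m_i=1$. Let $V$ be the finite-dimensional $\Lambda$-vector space with basis the simple orbit sets.

\subsubsection{Almost complex structures}
Identify the plane spanned by $\partial_s$ and $R$ in $T(\R\times Y)$ with $\C$. A complex structure $j'$ on $E$ and an antilinear map $\mu\colon E\to\C$ define an almost complex structure
\begin{equation}\label{acs} J'(e,v)=(\ii e+\mu(v),\,j'v),\qquad (e,v)\in\C\oplus E. \end{equation}
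Write $J$ for the structure defined by $(j,0)$. For $J$, the projection to $\R\times S^1$ is holomorphic.

Let $\cJ$ be the set of structures (\ref{acs}) such that $(j',\mu)$ lies in a fixed small $C^0$-neighbourhood of $(j,0)$, is independent of $s$ on each end, and has $\mu=0$ along the short orbits. They are tamed by $ds\wedge dt+\omega$. The form $\omega$ is non-negative on their complex lines, and vanishes only on $\C\oplus0$.

A {\bf curve} from $x$ to $y$ is a $J'$-holomorphic current $C=\sum d_aC_a$ asymptotic to $x$ as $s\to+\infty$ and to $y$ as $s\to-\infty$. It has a relative class $[C]\in H_2(Y;x,y)$ and an energy $\omega(C)\geq0$. It is {\bf reduced} if all $d_a=1$. A non-closed component has ends of both signs. Hence a curve without closed components is reduced as soon as one of $x$, $y$ is simple.

For generic $J'$, whether $\R$-invariant or not, all somewhere injective curves are regular. The trivial cylinders $\R\times\gamma$ over short orbits are regular automatically.

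\subsubsection{The index}
We use the following results of Hutchings. As in \cite[Theorem 1.8(b)]{H1} and \cite{LT}, they apply to the structures in $\cJ$. Let $I$ be the ECH index of a relative class, $\ind$ the Fredholm index, and $\delta(C)\geq0$ the count of singularities, which vanishes exactly for embedded curves.
\begin{enumerate}
\item[(F1)] $I$ is additive under concatenation, and adding $A\in H_2(Y)$ to a class changes it by $\langle c_1(\fs_\Gamma),A\rangle$. In particular, adding $[\Sigma]$ changes it by $2(r+1-g)$ \cite[Proposition 1.6]{H1}.
\item[(F2)] For reduced $C$, $\ind(C)\leq I(C)-2\delta(C)$, with equality if both ends are simple. If $\ind(C)=I(C)$, the multiplicities of the ends of a given sign at a hyperbolic orbit are $(1,\dots,1)$ when it is positive hyperbolic, and $(2,\dots,2)$ or $(2,\dots,2,1)$ when it is negative hyperbolic \cite{H1}, \cite[Theorem 4.15]{H2}.
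\item[(F3)] $I(C+C')\geq I(C)+I(C')+2C\cdot C'$. The pairing is bilinear and is non-negative on distinct irreducible curves. For an irreducible curve with $h$ hyperbolic ends, $2C\cdot C=2g(C)-2+\ind(C)+h+4\delta(C)$ \cite[Theorem 5.1]{H2}.
\item[(F4)] Curves with fixed ends and bounded energy, for a convergent sequence of almost complex structures, have a subsequence which converges to a broken curve, both as currents and as sets. The classes of the levels add up to the class of the sequence \cite[Lemma 9.8]{H1}, \cite[\S5]{H3}.
\end{enumerate}
By (F1), $I$ gives $V$ a relative grading, modulo an even integer.

For us every non-closed component has $h\geq2$. So (F2) and (F3) show that, if $C$ has no closed components and all $\ind(C_a)\geq0$, then
\begin{equation}\label{positivity} I(C)\geq\sum d_a\ind(C_a). \end{equation}
In the $\R$-invariant case, regular components other than trivial cylinders have $\ind\geq1$.

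For generic $\R$-invariant $J'\in\cJ$, define $\partial_{J'}\colon V\to V$ by counting the curves with $I=1$, modulo translation, with weights $T^{\omega(C)}$. The isomorphism theorem for general classes and complete local coefficients gives the following.

\begin{Thm}[Lee--Taubes {\cite[\S6.3]{LT}}]\label{LT}
$H_*(V,\partial_{J'})\cong HM^{-*}(Y,\fs_\Gamma;c)$.
\end{Thm}

\subsection{The tautological vector field}
Let $q\colon Y^{\times r}_{S^1}\to Z$ be the quotient map. The field $(R,\dots,R)$ descends to a continuous vector field $X_\infty$ on $Z$. If $R=\partial_t+b(t,z)$ in a fibrewise-holomorphic coordinate, then on the power sums $p_k=\sum z_i^k$ we have
\[ X_\infty p_k=k\sum z_i^{k-1}b(t,z_i). \]
These are smooth symmetric functions of the $z_i$. So $X_\infty$ is H\"older continuous, and smooth off the diagonal. It is locally Lipschitz near divisors whose multiplicities are at most two, because a smooth even function of $z_1-z_2$ is a Lipschitz function of $(z_1-z_2)^2$.

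Let $\jj$ be the complex structure on $\Tv Z$. For a vector field $X$ on $Z$ which lifts $\partial_t$, an {\bf $X$-solution} is a $C^1$ section $u$ of $\R\times Z$, over a domain in $\R\times S^1$, with
\[ \partial_su+\jj\big(\partial_tu-X(u)\big)=0. \]
A {\bf trajectory} is a solution on the whole cylinder with $\int|\partial_su|^2<\infty$. The loops $u(s,\cdot)$ will always have class $\Gamma$. We write $\zeta=s+\ii t$.

The next lemma is known \cite{DS,Smi,ST}; we include a short proof.

\begin{Lem}\label{taut}
$X_\infty$-solutions $u$ correspond bijectively to $J$-holomorphic currents $C_u$ of degree $r$ without fibre components. In particular, the closed orbits of $X_\infty$ of class $\Gamma$ are the orbit sets.
\end{Lem}
\begin{proof}
Such a current defines a continuous section which solves the equation off a discrete set, hence everywhere.

Conversely, let $u$ be a solution over a small disc; we may suppose that its points lie in a single chart. On the open set where the number of distinct points is maximal, $u=\sum m_iz_i$ with locally constant $m_i$. The equation for the first power sum of the $i$th cluster says that the graph of $z_i$ is $J$-holomorphic. Put $d=\prod_{i\neq k}(z_i-z_k)$ on this set, and $d=0$ elsewhere. Then $d$ is continuous, and $|\bar\partial d|\leq K|d|$ wherever $d\neq0$. Let $f$ be the Cauchy transform of $\bar\partial d/d$. By Rad\'o's theorem $e^{-f}d$ is holomorphic, so its zeros are isolated. The branches extend over these points by removal of singularities.
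\end{proof}

\subsection{A generic complex structure}
Let $B\subset Z$ be the closed set of divisors $D$ with $h^0(D)\geq2$. A non-constant holomorphic sphere in a fibre of $Z$ is contracted by the Abel--Jacobi map, so it lies in $B$. It sweeps out a class $k[\Sigma]$ with $k>0$, and its Chern number is $k(r+1-g)$.

\begin{Lem}\label{generic}
For generic $j$ the following hold.
\begin{enumerate}
\item[(a)] Somewhere injective $J$-curves without fibre components are regular. Those of index one have only simple branch points over $\R\times S^1$.
\item[(b)] If $r\leq g$, then $B$ is a countable union of submanifolds of codimension at least $2(g+1-r)$, and it misses the simple orbit sets. If $r<g/2$, it is empty.
\item[(c)] If $r=g-1$, then $B$ misses the section of every embedded index-one curve, without fibre components, between simple orbit sets. Moreover, no non-zero holomorphic one-form on $\Sigma_0=\pi^{-1}(0)$ vanishes at $g$ distinct points lying on short orbits.
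\end{enumerate}
\end{Lem}
\begin{proof}
(a) A curve contained in the tubes has zero energy. So a non-trivial component leaves the tubes, and outside them it has an open set of non-horizontal points where its projection to $Y$ is injective \cite[\S9]{H1}, \cite[Lecture 8]{Wen}. At those points, varying $j$ changes the $E$-component of the Cauchy--Riemann operator arbitrarily. By unique continuation, the universal linearisation of that component is onto, even when the branched covering of $\R\times S^1$ is held fixed.

The universal moduli space is therefore a manifold which submerges over the Hurwitz space of such coverings. Coverings with a non-simple branch point form strata of real codimension at least two. Now apply the Sard--Smale theorem.

(b) By Hurwitz's count, curves with a base-point-free pencil of degree $k$ depend on $2g-5+2k$ parameters. Choosing a member of the pencil and $r-k$ further points, we see that pairs $(\Sigma,D)$ with $h^0(D)\geq2$ depend on at most $2g-4+2r$ parameters, out of $3g-3+r$. They thus form an analytic subset of complex codimension at least $g+1-r$.

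A non-zero meromorphic quadratic differential cannot vanish on an open set. Hence variations of $j$ supported in any open subset of a fibre span the tangent space to Teichm\"uller space, with any number of marked points. Transversality gives the first statement. If $r<g/2$, then $2(g+1-r)>\dim Z$.

(c) The closure of the projection of a curve to $Y$ meets each fibre in a set of measure zero. Varying $j$ off this closure and off the tubes leaves the curve holomorphic, and moves $(\Sigma_t,u(\zeta))$ in an arbitrary direction. Pairs consisting of an index-one curve and a point $\zeta$ form a three-dimensional space, while meeting $B$ is a condition of real codimension at least four. This deals with the points $\zeta$ which are not branch values. For branch values the space is one-dimensional and the codimension is at least two, since a general divisor of degree at most $g$ with prescribed multiplicities has $h^0=1$. The last statement is a finite list of generic conditions on $j|\Sigma_0$.
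\end{proof}

Fix such a $j$. For simple $x$ and $y$, let $\cS(x,y)$ be the set of $J$-curves from $x$ to $y$ with $I=1$ and no fibre components, modulo translation. By (F2) they are embedded and have index one. We regard them as $X_\infty$-trajectories, and put
\[ \partial_\infty x=\sum_y\ \sum_{u\in\cS(x,y)}T^{\omega(C_u)}\,y. \]
We shall see in Proposition \ref{symplectic} that the sum converges.

\section{Floer theory on the relative symmetric product}\label{floer}
\subsection{Coercive vector fields}
Away from the closed orbits, Floer theory uses the Hamiltonian condition only to bound energy. We isolate the property that is needed.

Fix a smooth monotone function $\theta$, equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$, such that $\theta(1/2)=1/2$ and $\sqrt\theta$, $\sqrt{1-\theta}$ are smooth. For integers $a<b$ put $\chi_{a,b}(s)=\theta(s-a)-\theta(s-b)$. Then $|\chi_{a,b}'|\leq K\sqrt{\chi_{a,b}}$. Given a closed two-form $\Xi$ on $Z$ and a section $u$ over $[a,b+1]\times S^1$, set
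\[ \cA(a,b)=\int\chi_{a,b}\,u^*\Xi,\qquad \cE(a,b)=\int\chi_{a,b}\,|\partial_su|^2. \]
Both are additive under subdivision of $[a,b]$.

Suppose that $\Xi=\Xi_1+d\beta_1$ with $\Xi_1$ fibrewise-K\"ahler. Then $\cA$ is the integral of $\chi\,\Xi_1(\partial_su,\partial_tu)-\chi'\beta_1(\partial_tu)$. For an $X$-solution, $\partial_tu=X+\jj\partial_su$, and so there is a pointwise bound
\begin{equation}\label{pointwise}
\chi\,\Xi_1(\partial_su,\partial_tu)-\chi'\beta_1(\partial_tu)\;\geq\;\epsilon_0\chi|\partial_su|^2-K,
\end{equation}
with $\epsilon_0>0$. This holds even if $X$ depends on $s$, and $K$ depends on $X$ only through $\sup|X|$.

\begin{Defn}
A {\bf Floer field} is a smooth lift $X$ of $\partial_t$ to $Z$ with finitely many closed orbits of class $\Gamma$, all non-degenerate, near which $X$ is the horizontal field of a closed fibrewise-K\"ahler form. If $r\leq g$ we require these orbits to miss $B$.

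It is {\bf regular} if its trajectories are regular and, when $r=g-1$, those of index at most two miss $B$.

It is {\bf coercive} for the class $[\Xi]$ if there are $\epsilon,K>0$ such that $\cA(a,b)\geq\epsilon\,\cE(a,b)-K$ for all $a<b$ and all $X$-solutions.
\end{Defn}

A generic small perturbation away from the closed orbits makes a Floer field regular, by \cite{FHS} and Lemma \ref{generic}(b). The perturbation can be taken Hamiltonian if $X$ is.

Let $X$ be regular and coercive for $[\Xi]$. Trajectories with $\int u^*\Xi$ bounded above then have bounded energy. The usual compactness and gluing arguments \cite{HS} give a complex $CF(X;\Xi)$, in which a trajectory has weight $T^{\int u^*\Xi}$. Sphere bubbles are excluded by their positive Chern numbers when $r\geq g$, and by the conditions on $B$ when $r\leq g$. (Both are used when $r=g$.)

\begin{Lem}\label{continuation}
\begin{enumerate}
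\item[(a)] Coercivity of a Floer field depends only on $[\Xi]$, and is an open condition on this class.
\item[(b)] Let $X$ and $X'$ be regular and coercive for a class $[\Xi]$ which has a fibrewise-K\"ahler representative. Then $CF(X;\Xi)$ and $CF(X';\Xi)$ are homotopy equivalent. The matrix entries of the maps and homotopies have valuations bounded below in terms of $\Xi$, $\sup|X|$, $\sup|X'|$, and a lower bound for $\cA$ on $X$- and $X'$-solutions.
\item[(c)] If $X$ is regular and coercive for $[\Xi]=c^{[1]}$, then the homology of $CF(X;\Xi)$ is $HF_*(Z;W)_\Gamma$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) Adding $d\beta$ to $\Xi$ changes $\cA$ by $-\int\chi'\beta(\partial_tu)$, which is bounded by $K(1+\sqrt{\cE})$. This proves the first claim.

Any class in $H^2(Z;\R)$ has a representative $\Xi'$ which vanishes near the closed orbits. By Arzel\`a--Ascoli, a loop for which $\int_{S^1}|\partial_tu-X|^2dt$ is small enough lies where $\Xi'=0$. Hence, for a solution,
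\[ \int_{S^1}|\Xi'(\partial_su,\partial_tu)|\,dt\leq K\int_{S^1}|\partial_su|^2dt\quad\text{for every }s. \]
Applying this to a basis of $H^2(Z;\R)$ proves openness.

(b) The continuation maps and the homotopies count solutions for generic $s$-dependent fields. These fields equal $X$ or $X'$ outside at most two intervals of bounded length. Split $\int u^*\Xi$ accordingly, using (\ref{pointwise}) on those intervals and coercivity elsewhere. This bounds the energy in terms of $\int u^*\Xi$, and it bounds $\int u^*\Xi$ below as claimed. The standard argument now applies. When $r=g-1$, the moduli spaces of dimension at most one generically miss $B$.

(c) The class $c^{[1]}$ restricts on a fibre to a positive multiple of the divisor $\sym^{r-1}(\Sigma)$, which is ample \cite[VII.2.2]{ACGH}. So each class $W_\lambda=(1-\lambda)c^{[1]}+\lambda W$, $0\leq\lambda\leq1$, has a closed fibrewise-K\"ahler representative. The horizontal field of a generic one is a regular Floer field, coercive for $W_\lambda$, and it computes $HF_*(Z;W_\lambda)_\Gamma$.

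A loop of sections of class $\Gamma$ sweeps out a class $[S^1\times\Gamma]+A$ in $S^1\times Y$, with $A\in H_2(Y)$. On this torus of sections, $a^{[1]}$ takes the value $a(A)$, and $1^{[2]}$ gives the self-intersection number $2\Gamma\cdot A$. Therefore
\begin{equation}\label{periods}
\langle W,\text{torus}\rangle=2\pi\big(w(A)-2\pi\,\Gamma\cdot A\big)=c(A)=\langle c^{[1]},\text{torus}\rangle.
\end{equation}
Thus the weights defined by the various $W_\lambda$ differ only by a rescaling of the generators. By (a) and (b), $HF_*(Z;W_\lambda)_\Gamma$ is locally constant in $\lambda$, hence constant. Finally, apply (b) at $\lambda=0$.
\end{proof}

\subsection{Smoothing the tautological field}
\subsubsection{The approximations}
Regard each orbit set $x$ as a section of $Z$. Choose small, disjoint, closed tubular neighbourhoods $N_x$, with union $N$. If $x$ is simple, then $N_x$ misses the diagonal, and $X_\infty$ is a non-degenerate linear Hamiltonian field on it.

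If $x$ contains an orbit $\gamma$ with multiplicity at least two, define $f_x=\sum z_i^2$ on $N_x$, summing over the points of the divisor which lie in the tube of $\gamma$. This function is fibrewise holomorphic. It is a fibrewise submersion, because $p_2$ is a coordinate on $\sym^m(\C)$ for $m\geq2$. By (\ref{model}),
\[ X_\infty f_x=2\lambda_\gamma\sum|z_i|^2\geq0. \]

Mollify $X_\infty$ in charts, leaving it unchanged on the $N_x$ with $x$ simple. Near each non-simple $x$, add a vertical field which takes the value $1$ on $df_x$, multiplied by a small positive constant that dominates the error of mollification. We obtain smooth lifts $X_n$ of $\partial_t$ with these properties:
\begin{itemize}
\item $X_n\to X_\infty$ in $C^\alpha$ for some $\alpha>0$, and in $C^1_{\mathrm{loc}}$ off the diagonal;
\item the $X_n$ are locally uniformly Lipschitz where the multiplicities are at most two;
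\item $X_n=X_\infty$ on $N_x$ if $x$ is simple, and $\mathrm{Re}\,(X_nf_x)>0$ on $N_x$ otherwise.
\end{itemize}
For an $X_n$-solution in $N_x$, with $x$ non-simple,
\begin{equation}\label{drift}
\frac{d}{ds}\int_{S^1}\mathrm{Im}\,f_x(u)\,dt=\int_{S^1}\mathrm{Re}\,(X_nf_x)(u)\,dt>0.
\end{equation}
So $N_x$ contains no closed orbit, and a solution can stay in it only for an $s$-interval whose length is bounded in terms of $n$.

By Arzel\`a--Ascoli, all closed orbits of $X_n$ of class $\Gamma$ lie in $N$ when $n$ is large. They are therefore \emph{exactly the simple orbit sets}. After a further small perturbation, the $X_n$ are regular Floer fields.

\subsubsection{A uniform energy bound}
Represent $c^{[1]}$ by a closed form $\Xi$ which vanishes on $N$. The universal divisor pulls back under $q$ to a sum of diagonals, so
\[ q^*\Xi=\omega_1+\dots+\omega_r+d\beta \]
for an $S_r$-invariant one-form $\beta$, where $\omega_i$ is pulled back from the $i$th factor.

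We may suppose that $\beta$ vanishes at the points of each $q^{-1}(x)$. Indeed, adding $d(f\,dt)$ to $\Xi$, with $f$ locally constant on $N$, kills the periods of $\beta$ on these circles, and we can then subtract an exact form from $\beta$. With this normalisation, a section $u$ from $x$ to $y$ satisfies $\int u^*\Xi=\omega([u])$, where $[u]\in H_2(Y;x,y)$ is the class which it sweeps out.

\begin{Lem}\label{energy}
There is a constant $K$ with the following property, for all large $n\leq\infty$. For every $X_n$-solution $u$ on $[a,b+1]\times S^1$, there are intervals with integer endpoints, outside which $u$ lies in $N$, whose total length and total energy are at most $K(\cA(a,b)+K)$. In particular $\cA(a,b)\geq-K$.

For each large finite $n$, the field $X_n$ is coercive for $c^{[1]}$.
\end{Lem}
\begin{proof}
\emph{Step 1: the limiting equation.} By Lemma \ref{taut}, an $X_\infty$-solution lifts, on a branched cover, to a map $\tilde u$ into $Y^{\times r}_{S^1}$. Stokes' theorem gives
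\[ \cA(a,b)=\int\chi|\partial_s\tilde u|^2-\int\chi'\,\beta(\partial_t\tilde u). \]
We have $|\partial_t\tilde u|\leq K(1+|\partial_s\tilde u|)$, $|\partial_su|\leq K|\partial_s\tilde u|$ and $|\chi'|\leq K\sqrt\chi$. Hence, for some $\epsilon\in(0,\epsilon_0)$,
\begin{equation}\label{limit}
\cA(a,b)\geq\frac12\int\chi|\partial_s\tilde u|^2-K_1(\eta+\eta^2)\geq\epsilon\,\cE(a,b)-K_1(\eta+\eta^2).
\end{equation}
Here $\eta$ bounds $|\beta|$ along $\tilde u$ over $[a,a+1]\cup[b,b+1]$.

\emph{Step 2: intervals of bounded length.} As $n\to\infty$, a sequence of $X_n$-solutions with locally bounded energy has a subsequence which converges, in $C^1_{\mathrm{loc}}$ off a discrete set, to an $X_\infty$-solution. This is Gromov compactness for H\"older almost complex structures \cite{IS}, applied to the graphs. If the energy tends to zero, there is no bubbling and the limit is an orbit set.

It follows that each neighbourhood $N'$ of the orbit sets has a constant $\hbar(N')>0$ such that, for large $n$,
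\begin{equation}\label{quantum}
u(s,\cdot)\not\subset N'\quad\Longrightarrow\quad\int_{[s-1/2,\,s+1/2]\times S^1}|\partial_su|^2\geq\hbar(N').
\end{equation}
Choose a closed neighbourhood $N'\subset N$ over which $\beta$ is so small that $K_1(\eta+\eta^2)<\epsilon\hbar(N)/4$. Call an integer $k$ {\bf resting} if $u([k,k+1]\times S^1)\subset N'$. Choose $K_0$ larger than $K_1(\eta+\eta^2)$ for $\eta=\sup|\beta|$. Put $\hbar'=\hbar(N')/6$, and fix an integer $M\geq4K_0/(\epsilon\hbar')$.

We claim that, for large $n$ and $b-a\leq M$,
\begin{align}
\cA(a,b)&\geq\epsilon\,\cE(a,b)-K_0,\label{short}\\
\cA(a,b)&\geq\epsilon\,\cE(a,b)-\epsilon\hbar(N)/4\quad\text{if $a$ and $b$ are resting.}\label{rest}
\end{align}
A sequence of counterexamples would have bounded $\cE$, by (\ref{pointwise}), and so a limit on the open cylinder. By (\ref{pointwise}) again, the integrand of $\cA-\epsilon\cE$ is bounded below. Fatou's lemma then shows that the limit violates (\ref{limit}). (To apply (\ref{limit}) on the open cylinder, use the cut-offs $(\sqrt\chi-\sigma)_+^2$ and let $\sigma\to0$.)

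\emph{Step 3: arbitrary intervals.} Cut $[a,b]$ at all the resting integers, and let $[a',b']$ be one of the pieces. By (\ref{quantum}),
\[ \cE(a',b')\geq\hbar'(b'-a'-1). \]
Subdivide the piece into at most $1+(b'-a'-1)/M$ intervals of length at most $M$. Then (\ref{short}) gives
\begin{equation}\label{long} \cA(a',b')\geq\tfrac34\epsilon\,\cE(a',b')-K_0. \end{equation}

Apart from the first and last, each piece has resting endpoints. Call such a piece {\bf quiet} if $u$ stays in $N$ over $[a',b'+1]$, and an {\bf excursion} otherwise. A quiet piece has $\cA=0$. An excursion has $\cE\geq\hbar(N)/2$ by (\ref{quantum}), and it satisfies
\[ \cA(a',b')\geq\tfrac12\epsilon\,\cE(a',b'). \]
This follows from (\ref{rest}) if $b'-a'\leq M$. Otherwise $\cE\geq\hbar'M\geq4K_0/\epsilon$, and it follows from (\ref{long}). Summing over the pieces, we bound the number, length and energy of the non-quiet ones by $K(\cA(a,b)+K)$.

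For coercivity, it remains to bound the energy of a maximal run of quiet pieces by a constant depending on $n$. The run lies in a single $N_x$ and has $\cA=0$. If $x$ is simple, (\ref{limit}) gives the bound. If not, (\ref{drift}) bounds the length of the run, and then (\ref{pointwise}) bounds its energy.
\end{proof}

\subsection{Linear theory}
\begin{Lem}\label{index}
A section $u$ between simple orbit sets $x$ and $y$ has Floer index $I([u])$.
\end{Lem}
\begin{proof}
Trivialise $E$ along the orbits by $\varphi$. By definition,
\[ I=c_\varphi(E)+Q_\varphi+\sum_{\gamma\in x}\CZ_\varphi(\gamma)-\sum_{\gamma\in y}\CZ_\varphi(\gamma), \]
where $c_\varphi$ is the relative Chern number and $Q_\varphi$ the relative self-intersection number.

Make $u$ transverse to the diagonal, with intersection number $k$. It then sweeps out an embedded surface, with normal bundle $\cN$. The projection $E\to\cN$ vanishes exactly at the branch points, with total multiplicity $k$. The ends have no writhe, so \cite[Proposition 3.1(b)]{H1} gives $Q_\varphi=c_\varphi(\cN)=c_\varphi(E)+k$.

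The square of the Jacobian of $q$ is a map $(\bigotimes_iE_{z_i})^{2}\to(\det\Tv Z)^{2}$ which vanishes simply along the diagonal. So $\varphi$ trivialises $(\det\Tv Z)^2$ along $x$ and $y$, and the relative degree of this bundle on $u$ is
\[ 2c_\varphi(E)+k=c_\varphi(E)+Q_\varphi. \]

It remains to see that the Conley--Zehnder index of $x$, normalised by this trivialisation of $\det^2$, is $\sum\CZ_\varphi(\gamma)$. Along $x$, the bundle $\Tv Z$ is the sum of the push-forwards of the bundles $E|\gamma$ under the coverings $\gamma\to S^1$. Push-forward preserves spectral flow. So it suffices to check one linear flow on an orbit of period $p$, and we take the rotation through $2\pi\vartheta$ with $0<\vartheta<1$, whose index is $1$.

In the frame $e^{-2\pi\ii lt/p}$, $0\leq l<p$, the push-forward is a sum of rotations through $2\pi(\vartheta+l)/p$, and has index $p$. The squared determinant of this frame has winding number $-(p-1)$ relative to $\varphi$. The normalised index is thus $p-(p-1)=1$, as required.
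\end{proof}

\begin{Lem}\label{local}
Let $u\in\cS(x,y)$ and $p>2$. There is a $W^{1,p}$-neighbourhood of $u$ which, for all large $n\leq\infty$, contains exactly one $X_n$-trajectory up to translation.
\end{Lem}
\begin{proof}
By Lemma \ref{generic}(a), $u$ meets the diagonal at finitely many points, and $X_\infty$ is Lipschitz near them. The linearisation $D_u\colon W^{1,p}\to L^p$ is therefore a Cauchy--Riemann operator with bounded coefficients. It has index one by Lemma \ref{index}.

We claim that $D_u$ is onto. Away from the branch values, sections of $u^*\Tv Z$ are the same as sections of $E\cong\cN$ over $C_u$, and $D_u$ is the normal operator $D_\cN$ of $C_u$. Let $\eta$ be smooth, with compact support disjoint from the branch values. Since $C_u$ is regular, $D_\cN\xi=\eta$ has a smooth solution which decays exponentially.

Near a branch point, choose a coordinate $\sigma$ on $C_u$ with $\zeta-\zeta_0=\sigma^2$. The map $E\to\cN$ is $\sigma$ times a unit. So $\xi$ corresponds to a vertical displacement $a(\sigma)/\sigma$ with $a$ smooth. The induced variation of $p_k$ is
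\[ k\,\big(z(\sigma)^{k-1}a(\sigma)-z(-\sigma)^{k-1}a(-\sigma)\big)/\sigma, \]
which is bounded. Thus $\xi$ gives a bounded section of $u^*\Tv Z$ which solves $D_u\xi=\eta$ off a finite set. It solves the equation weakly everywhere, and so lies in $W^{1,p}$. The image of $D_u$ is therefore dense, and it is closed. This proves the claim.

Let $F_n$ be the Floer operator of $X_n$, in a chart of the space of $W^{1,p}$ sections. Since $X_n=X_\infty$ near the ends, $F_n(u)\to0$ in $L^p$. Also $\|DF_n(v)-D_u\|\to0$ as $n\to\infty$ and $v\to u$. Indeed, on a compact part of the cylinder the coefficients $DX_n(v)-DX_\infty(u)$ are uniformly bounded and tend to zero off a finite set. They therefore tend to zero in $L^p$, and $W^{1,p}\subset L^\infty$.

The kernel of $D_u$ is spanned by $\partial_su$. Fix the translation by a hypersurface constraint at a point where $\partial_su\neq0$. On this slice, the contraction mapping principle gives a unique zero of $F_n$ in a ball whose radius is independent of $n$, and these zeros tend to $u$. The contraction estimate passes to the limit, which gives uniqueness for $n=\infty$.
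\end{proof}

\subsection{Comparing the differentials}
\begin{Prop}\label{symplectic}
Each $\cS(x,y)$ has finitely many elements below any given energy. Moreover $\partial_\infty^2=0$, and $H_*(V,\partial_\infty)\cong HF_*(Z;W)_\Gamma$.
\end{Prop}
\begin{proof}
Let $u_n$ be index-one $X_n$-trajectories from $x$ to $y$, with $\int u_n^*\Xi$ bounded above. By Lemma \ref{energy} they have boundedly many excursions, of bounded length and energy. By (\ref{pointwise}) they also have bounded energy on every other unit interval.

Pass to a subsequence, and group the excursions into clusters which stay at bounded distance from one another. Around each cluster, the translated $u_n$ converge modulo bubbling to an $X_\infty$-solution $u^i$. Its ends lie in $N$, so by (\ref{limit}) it has finite energy and corresponds to a $J$-curve. Between consecutive clusters, $u_n$ stays in a single $N_z$, which retracts to a circle. Hence $[u_n]=\sum[u^i]+k[\Sigma]$, where $k\geq0$ vanishes only if there are no bubbles. By Lemma \ref{index} and (F1),
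\begin{equation}\label{sum} 1=\sum I([u^i])+2k(r+1-g). \end{equation}
By (\ref{positivity}), $I([u^i])\geq0$, with equality only if $u^i$ is independent of $s$.

We claim that $k=0$. If $r\geq g$ this follows from (\ref{sum}). If $r<g/2$ there are no spheres. If $r=g-1$, then one $u^i$ belongs to $\cS(x,y)$ and the others are constant at $x$ or $y$. All of them miss $B$, so no sphere can be attached to them.

In the absence of bubbles each $u^i$ leaves the interior of $N$, so there is only one cluster. Outside a fixed interval, $u_n$ lies in $N_x$ or $N_y$, where the equation is linear and solutions decay exponentially. Thus $u_n$ converges in $W^{1,p}$ to an element of $\cS(x,y)$.

The same argument applies to a sequence in $\cS(x,y)$ of bounded energy. With Lemma \ref{local}, this proves the finiteness statement. It also shows that the differentials $\partial_n$ of $CF(X_n;\Xi)$ converge $T$-adically to $\partial_\infty$, as matrices on $V$. In particular $\partial_\infty^2=0$.

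Let $d_i=\dim HF_i(Z;W)_\Gamma$. By Lemmas \ref{continuation}(c) and \ref{energy}, $\dim H_i(V,\partial_n)=d_i$. Rank can only drop in a limit, so $\dim H_i(V,\partial_\infty)\geq d_i$.

For the opposite inequality, compare $X_n$ with one fixed Hamiltonian field, and choose a homotopy equivalence from the complex of the latter to its homology. The lower bound for $\cA$ in Lemma \ref{energy} is uniform in $n$. So Lemma \ref{continuation}(b) gives
\[ \mathrm{id}_V=P_n+\partial_nh_n+h_n\partial_n, \]
where $P_n$ has rank at most $d_i$ in degree $i$, and the entries of $h_n$ have valuations bounded below independently of $n$. Hence $P_n+\partial_\infty h_n+h_n\partial_\infty$ tends to the identity, and is invertible for large $n$. It maps $\ker\partial_\infty$ into $\mathrm{im}\,P_n+\mathrm{im}\,\partial_\infty$. Therefore $\dim H_i(V,\partial_\infty)\leq d_i$.
\end{proof}

\section{Bubbling of fibres}\label{pfh}
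\subsection{Changing the almost complex structure}
We shall show that $\partial_{J'}$ approaches $\partial_\infty$ as $J'\to J$ in a suitable direction. To keep the rank from dropping in this limit, we need more than the invariance of the homology.

\begin{Lem}\label{closed}
If the neighbourhood defining $\cJ$ is small enough, then generic elements of $\cJ$, and generic paths in $\cJ$, have no closed curves.
\end{Lem}
\begin{proof}
Let $f$ be the projection of a closed curve $C$ to $\R\times S^1$. By (\ref{acs}), $\|\bar\partial f\|^2_{L^2}\leq K\sup|\mu|^2\,\omega(C)$. Since $\int f^*(ds\wedge dt)=0$, the same bound holds for $\partial f$.

Because $g\geq2$, the class $c_1(E)$ has a representative $-k\omega+dt\wedge\beta'$ with $k$ a positive function. Its integral over $C$ is at most $(-\min k+K\sup|\mu|)\,\omega(C)$, which is negative. As $[C]^2=0$, adjunction gives $\ind(C)=\langle c_1(E),[C]\rangle-2\delta(C)$ for somewhere injective $C$. This is negative and even, so it is at most $-2$.
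\end{proof}

\begin{Prop}\label{conjugate}
For generic $\R$-invariant $J',J''\in\cJ$, there is a degree-preserving map $\Phi\colon V\to V$ with $\Phi\partial_{J'}=\partial_{J''}\Phi$, such that the entries of $\Phi-\mathrm{id}$ have positive valuation.
\end{Prop}
\begin{proof}
Choose a generic element of $\cJ$ which equals $J'$ for $s\gg0$ and $J''$ for $s\ll0$. Let $\Phi$ count its curves with $I=0$ between simple orbit sets, with weights $T^{\omega(C)}$.

By Lemma \ref{closed} and (\ref{positivity}), every level of a broken curve has $I\geq0$, and a non-trivial $\R$-invariant level has $I\geq1$. By (F2), curves between simple orbit sets with $I\leq1$ are embedded and have $\ind=I$. So (F4) shows that $\Phi$ is well defined. The curves of zero energy are the unions of trivial cylinders, and they contribute the identity.

Now consider the one-manifold of curves with $I=1$ in a fixed class, between simple $x$ and $y$. At an end they break into two levels, of indices $I=1$ and $I=0$, which meet at an orbit set $z$. Each level has a simple end, so it is reduced and has $\ind=I$. By (F2), the two levels have the same end multiplicities at $z$.

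The genus of our curves is fixed by adjunction, so they also converge to a building in the sense of \cite{BEHWZ}. Any further levels are covers of trivial cylinders over $z$, of total index zero. Such a cover of a hyperbolic cylinder has index equal to its number of branch points, so these levels are unbranched and can be discarded.

Ordinary gluing therefore gives one end of the moduli space for each way of matching the ends of the two levels, as in \cite[\S5.4]{H3}. An orbit of multiplicity $m$ in $z$ contributes a factor $m!$ if it is positive hyperbolic, and $2^{\lfloor m/2\rfloor}\lfloor m/2\rfloor!$ if it is negative hyperbolic. The product is $1$ if $z$ is simple and is even otherwise. Counting ends modulo two gives $\Phi\partial_{J'}=\partial_{J''}\Phi$.
\end{proof}

\subsection{Where fibres can bubble}
For an effective divisor $D$ on a Riemann surface $\Sigma$, put
\[ \langle D\rangle=\ker\big(H^1(\Sigma,\cO)\to H^1(\Sigma,\cO(D))\big). \]
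This is the annihilator of the holomorphic one-forms which vanish on $D$. If $h^0(D)=1$, it is isomorphic to $H^0(\cO_D(D))=T_D\sym^r(\Sigma)$.

The flow of $R$ identifies the part of $\R\times Y$ over a small disc $\Delta$ with $\Delta\times\Sigma$. So the following lemma describes our situation locally.

\begin{Lem}\label{bubble}
Let $\Delta\subset\C$ be a disc about $0$. Consider almost complex structures
\[ J_n(e,v)=(\ii e+\delta_n\mu_n(v),\,j_nv) \]
on $\Delta\times\Sigma$, where $0<\delta_n\to0$, and $j_n\to j$, $\mu_n\to\mu$ in $C^\infty$. Suppose that $J_n$-holomorphic currents $C_n$ converge to $C+m(\{0\}\times\Sigma)$, with $m\geq1$. Suppose that $C$ has no fibre component, and meets $\{0\}\times\Sigma$ in a divisor $D$ with $h^0(D)=1$. Then the Dolbeault class $\nu$ of $\mu|\{0\}\times\Sigma$ lies in $\langle D\rangle$.
\end{Lem}
\begin{proof}
We use induction on $m$. Let $r=\deg D$.

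\emph{Step 1: rescaling.} Let $U\subset\Sigma$ be a union of small open discs about the points of $D$. Shrink $\Delta$ so that $C$ projects into a compact subset of $U$. Let $P_n\subset\Delta$ be the projection of $C_n\setminus(\Delta\times U)$. These sets are non-empty and shrink to $0$. Choose $\zeta_n\in P_n$, and put
\[ \rho_n=\max(\delta_n,\operatorname{diam}P_n),\qquad \hat\zeta=(\zeta-\zeta_n)/\rho_n. \]
We may assume that $\delta_n/\rho_n\to\kappa\in[0,1]$.

In the coordinate $\hat\zeta$, the $J_n$ converge to the structure $(e,v)\mapsto(\ii e+\kappa\mu(v),jv)$ on $\C\times\Sigma$, with $\mu$ and $j$ evaluated at $\zeta=0$. A graph $\hat\zeta=f(z)$ is holomorphic for this structure when $\bar\partial f=\ii\kappa\mu/2$. So it is the holomorphic affine line bundle over $\Sigma$ with class $\ii\kappa\nu/2$. Compactify it to a ruled surface by adding a section $S$ at infinity.

The rescaled currents have degree $r$ over the $\hat\zeta$-plane, and an area form $\omega_\Sigma$ has bounded integral on them. So a subsequence converges to a holomorphic current $\hat C$. The ruled surface is tamed by $K\omega_\Sigma$ plus the Fubini--Study form in $\hat\zeta$, so $\hat C$ has finite area in it. By Bishop's theorem its closure is an effective divisor, not containing $S$.

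Over $\Sigma\setminus\bar U$, the rescaled currents lie in $\{|\hat\zeta|\leq1\}$ and have degree $m$. Thus, in a local holomorphic affine coordinate $y$ on the rulings, $\hat C$ has an equation
\begin{equation}\label{poly} a_m(z)y^m+a_{m-1}(z)y^{m-1}+\dots+a_0(z)=0. \end{equation}
The zeros of $a_m$ form the divisor $\hat D$ in which the closure meets $S$. It is supported in $\bar U$.

\emph{Step 2: $\hat D=D$.} Let $f$ be holomorphic near $\bar U$, and approximate it by functions $f_n$ which are holomorphic for $j_n(\zeta_n)$. On the pair of vectors $(e,v)$, $J_n(e,v)$ we have
\[ |df_n\wedge d\zeta|\leq K\big(\delta_n|v|^2+|\zeta-\zeta_n|\,|e|\,|v|\big). \]
For $L>1$ and small $\varepsilon$, the part of $C_n$ over the annulus $L\rho_n\leq|\zeta-\zeta_n|\leq\varepsilon$ lies in $\Delta\times U$. On it $\int|v|^2\leq K$. Also $ds\wedge dt$ takes the value $|e|^2+O(\delta_n|e||v|)$ on our pair of vectors, and its integral is at most $\pi r\varepsilon^2$. Hence $\int|e|^2\leq K(\varepsilon+\delta_n)^2$, and
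\[ \Big|\int\frac{df_n\wedge d\zeta}{\zeta-\zeta_n}\Big|\leq K(L^{-1}+\varepsilon+\delta_n). \]
By Stokes' theorem, this bounds the difference between the integrals of $f_n\,d\zeta/(\zeta-\zeta_n)$ over the two boundaries. Average over nearby radii and let $n\to\infty$; then let $L\to\infty$ and $\varepsilon\to0$. We obtain $\sum_{z\in\hat D}f(z)=\sum_{z\in D}f(z)$. Since $f$ was arbitrary, $\hat D=D$.

\emph{Step 3: the trace.} The mean $-a_{m-1}/(ma_m)$ of the roots of (\ref{poly}) is a meromorphic section of the affine bundle, with poles bounded by $D$. Hence $\kappa\nu\in\langle D\rangle$. If $\kappa>0$, we are done.

If $\kappa=0$, the affine bundle is trivial. Each $a_k/a_m$ then belongs to $H^0(\cO(D))$, and so is constant. Thus
\[ \hat C=\C\times D+\sum m_i(\{y_i\}\times\Sigma),\qquad\sum m_i=m. \]
In this case $\rho_n=\operatorname{diam}P_n$ for large $n$. The rescaled sets $P_n$ have diameter one and accumulate only at the $y_i$, so there are at least two distinct $y_i$. This is impossible if $m=1$. If $m>1$, then $m_1<m$, and we apply the inductive hypothesis to the rescaled sequence near $y_1$, with $\delta_n/\rho_n$ in place of $\delta_n$.
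\end{proof}

\subsection{Choosing the perturbation}
Let $H\to S^1$ be the vector bundle with fibres $H^1(\Sigma_t,\cO)$, and let $\nu$ be a section of it. It can be represented by an antilinear map $\mu\colon E\to\C$ which vanishes on the tubes. This is because, by Serre duality, the forms supported in any open subset of a fibre span $H^1(\Sigma_t,\cO)$.

Choose $0<\delta_n\to0$, and generic $\R$-invariant structures $J_n\in\cJ$ defined by pairs $(j_n,\delta_n\mu_n)$, with $j_n\to j$ and $\mu_n\to\mu$. We say that $J_n$ approaches $J$ {\bf in the direction $\nu$}. The direction is chosen as follows.
\begin{itemize}
\item If $r\geq g$, any $\nu$ will do.
\item If $r<g/2$, we require that $\nu(t)\notin\langle D\rangle$ for all $t$ and all $D\in\sym^r(\Sigma_t)$. These subspaces sweep out a set of real codimension at least $2(g-2r)\geq2$ in $H$, so a generic $\nu$ has this property.
\item If $r=g-1$, we require that $\nu(t)\notin\langle x(t)\rangle$ for all $t$ and all simple $x$. This too is a generic condition.
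\end{itemize}

In the last case, the quotients $H/\langle D\rangle$ form a complex line bundle over $Z\setminus B$,
\[ \mathcal{L}\cong\det H\otimes(\det\Tv Z)^{-1}. \]
The section $\nu$ projects to a section $\bar\nu$ of $\mathcal L$, whose zero-set meets each fibre in a canonical divisor. For $u\in\cS(x,y)$, the section $\bar\nu\circ u$ is non-zero near both ends. Let $e_\nu(u)\in\Z$ be its algebraic number of zeros.

\begin{Lem}\label{euler}
Let $r=g-1$. For either parity of the grading, $\nu$ can be chosen so that $e_\nu(u)=0$ for all $u\in\cS(x,y)$ with $x$ of that parity.
\end{Lem}
\begin{proof}
Trivialise $\det H$. Then $\bar\nu$ trivialises $\det\Tv Z$ along each simple $x$, and so defines an integer Conley--Zehnder index $\CZ_\nu(x)$. For $u\in\cS(x,y)$ the index formula reads
\[ 1=\CZ_\nu(x)-\CZ_\nu(y)-2e_\nu(u). \]

The hyperplanes $\langle x(0)\rangle$ are pairwise distinct. For if two of them coincided, a non-zero holomorphic one-form would vanish on the union of two different simple orbit sets in $\Sigma_0$, contrary to Lemma \ref{generic}(c). We may therefore insert into $\nu$, near $t=0$, a loop which links one of these hyperplanes once and does not link the others. This changes one $\CZ_\nu(x)$ by $\pm2$ and leaves the rest unchanged.

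So we can arrange that $\CZ_\nu$ takes only the values $0$ and $1$, and then $e_\nu(u)=0$ whenever $\CZ_\nu(x)$ is odd. Alternatively we can arrange that it takes only the values $1$ and $2$, and then $e_\nu(u)=0$ whenever $\CZ_\nu(x)$ is even.
\end{proof}

\subsection{Cancelling the bubbles}
\begin{Prop}\label{cancel}
Let $J_n$ approach $J$ in a direction $\nu$ chosen as above, and let $x$ and $y$ be simple. If $r=g-1$, assume that $e_\nu(u)=0$ for all $u\in\cS(x,y)$. Then $\langle\partial_{J_n}x,y\rangle$ converges $T$-adically to $\langle\partial_\infty x,y\rangle$.
\end{Prop}
\begin{proof}
Fix an energy bound. By (F4), only finitely many classes with $I=1$ below this bound contain $J_n$-curves for large $n$, or $J$-curves. Let $A$ be one of them. We must show that, for large $n$, the number of $J_n$-curves in the class $A$, modulo translation, is congruent modulo two to the number of $u\in\cS(x,y)$ with $[u]=A$.

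\emph{Step 1: the possible limits.} A sequence of such curves has a subsequence which converges to a broken $J$-curve. Each level is the sum of a curve $C_{u^i}$ and some fibres. Equation (\ref{sum}) holds, with $k$ the total multiplicity of the fibres.

If $r\geq g$, this forces $k=0$. If $r<g/2$, then $k=0$ by Lemma \ref{bubble}. If $r=g-1$, exactly one $u^i$ is non-constant, and it belongs to $\cS(x,y)$. The others equal $x$ or $y$, and by Lemma \ref{bubble} their levels contain no fibres.

So in every case the limit is a single level, consisting of $C_u$ and $m\geq0$ fibres, with $u\in\cS(x,y)$ and $[u]=A-m[\Sigma]$. We can have $m>0$ only when $r=g-1$, and then the fibres lie over zeros of $\bar\nu\circ u$. There are finitely many such $u$. For large $n$, the $J_n$-curves in the class $A$ are partitioned according to the $u$ which they approximate.

If $m=0$, the limit is embedded, has multiplicity one and has simple ends. The convergence is then smooth, with uniform exponential decay at the ends. Since $C_u$ is regular, the implicit function theorem gives exactly one nearby $J_n$-curve, modulo translation.

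It remains to show that, when $r=g-1$ and $m\geq1$, the number of curves which approximate a given $u$ is even.

\emph{Step 2: a deformation which depends on $u$.} Fix a parametrisation of $u$, and choose $s_0$ so that $\bar\nu\circ u\neq0$ for $|s|\geq s_0-1$. Since $e_\nu(u)=0$, the section $\bar\nu\circ u$ can be modified over $\{|s|<s_0\}$ so that it vanishes nowhere. Lift this modification to a smooth antilinear map $\mu'\colon E\to\C$, now depending on $s$, which is supported in $\{|s|<s_0\}$ and vanishes on the tubes. Then
\begin{equation}\label{miss} [\mu+\mu'](\zeta)\notin\langle u(\zeta)\rangle\quad\text{for all }\zeta\in\R\times S^1. \end{equation}
Choose generic paths $J_n^\lambda$ in $\cJ$, $0\leq\lambda\leq1$, defined by pairs $(j_n,\delta_n\mu_n^\lambda)$ with $\mu_n^\lambda\to\mu+\lambda\mu'$. We take $J_n^0=J_n$, and $J_n^\lambda=J_n$ for $|s|\geq s_0$.

The deformed structures are not translation-invariant, so we replace the quotient by $\R$ with an incidence condition. Choose a small closed disc $\Delta_0\subset\{s>s_0\}$, with centre $\zeta_0$, over which $C_u$ is unbranched and has a sheet $z(\zeta)$ with $\partial_sz(\zeta_0)\neq0$. Let $\ell$ be a short closed arc in the fibre over $\zeta_0$, passing through $z(\zeta_0)$ and transverse to $\partial_sz(\zeta_0)$.

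Let $\cM_n$ be the set of pairs $(\lambda,C)$ such that $C$ is a $J_n^\lambda$-curve in the class $A$ which meets $\ell$, and whose part over $\Delta_0$ lies in the closed $\varepsilon$-neighbourhood of $C_u$.

To choose $\varepsilon$, consider the translates of the finitely many elements of $\cS(x,y)$ below our energy bound, together with the constant sections $x$ and $y$. They form a compact family. By unique continuation, $u$ is the only member which agrees with $u$ over $\Delta_0$. So, for small $\varepsilon$, the only members which lie within $\varepsilon$ of $C_u$ over $\Delta_0$ are small translates of $u$. Of these, only $u$ meets $\ell$.

\emph{Step 3: the cobordism.} Consider a sequence $(\lambda_n,C_n)\in\cM_n$ with $n\to\infty$. As in Step 1, a subsequence converges to a broken $J$-curve with exactly one non-constant section. By the choice of $\varepsilon$, the untranslated limit is $C_u$ plus fibres. Any other level lies where $J_n^\lambda=J_n$, so Lemma \ref{bubble} shows that it is trivial. Hence the limit is $C_u$ plus $m$ fibres. By the same lemma these fibres lie over $\{|s|\leq s_0\}$, and (\ref{miss}) shows that $\lambda_n$ cannot tend to $1$.

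We draw four conclusions for large $n$:
\begin{itemize}
\item $\cM_n$ has no point with $\lambda=1$;
\item over $\Delta_0$, each of its curves is $C^1$-close to $C_u$, so it lies in the open $\varepsilon$-neighbourhood and meets $\ell$ exactly once, at an interior point;
\item its curves lie in the tubes outside a fixed $s$-interval;
\item its points with $\lambda=0$ correspond bijectively to the translation classes of $J_n$-curves which approximate $u$.
\end{itemize}

Fix such an $n$. By Lemma \ref{closed}, the curves in $\cM_n$ have no closed components, so they are reduced. Meeting $\ell$ is a condition of codimension one, and $\lambda$ adds one dimension. By genericity and (F2), the stratum containing $(\lambda,C)$ is thus a manifold of dimension $1-2\delta(C)$. So all the curves are embedded, and $\cM_n$ is a one-manifold whose boundary lies at $\lambda=0$.

This one-manifold is compact. A sequence in it cannot break, because its ends lie in the tubes. Its limit as a current satisfies the closed conditions which define $\cM_n$. That limit is therefore embedded, with multiplicity one and simple ends, and the convergence takes place in $\cM_n$. Hence the number of boundary points is even.
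\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a generic $\R$-invariant $J'\in\cJ$, and let $V_i$ be a graded piece of $V$. Choose $\nu$ as above; if $r=g-1$, use Lemma \ref{euler} for the parity of $i$. By Proposition \ref{cancel}, $\partial_{J_n}|V_i$ converges to $\partial_\infty|V_i$.

By Proposition \ref{conjugate}, $\partial_{J_n}=\Phi_n\partial_{J'}\Phi_n^{-1}$, where the entries of $\Phi_n$ and $\Phi_n^{-1}$ have non-negative valuation. By the Cauchy--Binet formula, the least valuation of a $k\times k$ minor of $\partial_{J_n}|V_i$ therefore equals that for $\partial_{J'}|V_i$, for every $k$ and $n$. The same then holds for the limit. So $\partial_\infty|V_i$ and $\partial_{J'}|V_i$ have the same rank.

This is true for every $i$. Proposition \ref{symplectic} and Theorem \ref{LT} now give
\[ HF_*(Z;W)_\Gamma\cong H_*(V,\partial_\infty)\cong H_*(V,\partial_{J'})\cong HM^{-*}(Y,\fs_\Gamma;c).\qedhere \]
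\end{proof}

\begin{thebibliography}{BEHWZ}
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.
\bibitem[BEHWZ]{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).
\bibitem[Che]{Che} G. Chen, \emph{On cobordism maps on periodic Floer homology}, Algebr. Geom. Topol. 21 (2021); arXiv:1709.04270.
\bibitem[CGH]{CGH} V. Colin, P. Ghiggini and K. Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology via open book decompositions I}, Publ. Math. IH\'ES 139 (2024); arXiv:1208.1074.
\bibitem[DS]{DS} S. Donaldson and I. Smith, \emph{Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology 42 (2003).
\bibitem[FHS]{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).
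\bibitem[HS]{HS} H. Hofer and D. Salamon, \emph{Floer homology and Novikov rings}, The Floer memorial volume, Birkh\"auser, 1995.
\bibitem[H1]{H1} M. Hutchings, \emph{An index inequality for embedded pseudoholomorphic curves in symplectizations}, J. Eur. Math. Soc. 4 (2002).
\bibitem[H2]{H2} M. Hutchings, \emph{The embedded contact homology index revisited}, CRM Proc. Lecture Notes 49 (2009); arXiv:0805.1240.
\bibitem[H3]{H3} M. Hutchings, \emph{Lecture notes on embedded contact homology}, Bolyai Soc. Math. Stud. 26 (2014); arXiv:1303.5789.
\bibitem[H4]{H4} M. Hutchings, \emph{Beyond ECH capacities}, Geom. Topol. 20 (2016).
\bibitem[IS]{IS} S. Ivashkovich and V. Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Internat. Math. Res. Notices (2000), no. 22.
\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.
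\bibitem[LO]{LO} H. V. L\^e and K. Ono, \emph{Symplectic fixed points, the Calabi invariant and Novikov homology}, Topology 34 (1995).
\bibitem[LP]{LP} J. Lee and T. Parker, \emph{A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces}, J. Differential Geom. 77 (2007).
\bibitem[LT]{LT} Y.-J. Lee and C. H. Taubes, \emph{Periodic Floer homology and Seiberg--Witten--Floer cohomology}, J. Symplectic Geom. 10 (2012); arXiv:0906.0383.
\bibitem[Per]{Per} T. Perutz, \emph{Symplectic fibrations and the abelian vortex equations}, Comm. Math. Phys. 278 (2008); arXiv:math/0606063.
\bibitem[Sal]{Sal} D. Salamon, \emph{Seiberg--Witten invariants of mapping tori, symplectic fixed points, and Lefschetz numbers}, Turkish J. Math. 23 (1999).
\bibitem[ST]{ST} B. Siebert and G. Tian, \emph{Weierstrass polynomials and plane pseudo-holomorphic curves}, Chinese Ann. Math. Ser. B 23 (2002).
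\bibitem[Smi]{Smi} I. Smith, \emph{Serre--Taubes duality for pseudoholomorphic curves}, Topology 42 (2003).
\bibitem[U1]{U1} M. Usher, \emph{The Gromov invariant and the Donaldson--Smith standard surface count}, Geom. Topol. 8 (2004), 565--610.
\bibitem[U2]{U2} M. Usher, \emph{Vortices and a TQFT for Lefschetz fibrations on 4-manifolds}, Algebr. Geom. Topol. 6 (2006), 1677--1743.
\bibitem[Wen]{Wen} C. Wendl, \emph{Lectures on symplectic field theory}, arXiv:1612.01009.
\end{thebibliography}

\end{document}
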